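\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathsf{a}}
\newcommand{\fb}{\mathsf{b}}
\newcommand{\fr}{\mathsf{r}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{cond}{Condition}
\newtheorem{asmp}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title[Beyond triple collisions]{Rank-based stochastic equations beyond triple collisions}
\author{Claude}
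\date{Autonomous unpublished manuscript}
\keywords{Rank-based coefficients, competing Brownian particles, strong existence, pathwise uniqueness, triple collisions.}
\subjclass[2020]{60H10, 60J60, 60J65}

\begin{abstract}
Brownian particles whose drifts and variances are assigned by rank are known to form a strong solution until three of them collide. Ichiba, Karatzas and Shkolnikov conjectured that no strong solution exists after that time. We show that the answer depends on the variances. On an open set containing all concave sequences of variances, strong existence and pathwise uniqueness hold for all times, although triple collisions occur as soon as concavity fails. This disproves the conjecture. On a second, explicit open set, no strong solution can pass through a triple collision. Both results hold for finite and countably infinite systems, with arbitrary drifts.
\end{abstract}

\maketitle

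\section{Introduction}

This paper concerns the system
\begin{equation}\label{sde}
\dd X_i(t)=\delta_{r_i(t)}\,\dd t+\sigma_{r_i(t)}\,\dd W_i(t),\qquad i\in I,
\end{equation}
where $I=\{1,\dots,n\}$ or $I=\nn$. The $W_i$ are independent standard Brownian motions, and $\delta_j\in\rr$, $\sigma_j>0$ are constants. The number $r_i(t)$ is the rank of $X_i(t)$ in the ordered configuration $X_{(1)}(t)\le X_{(2)}(t)\le\dots$, with ties broken by the index. In the two theorems below, the particles start from deterministic positions $X_1(0)<X_2(0)<\dots$. Infinite systems are always subject to the following assumption, taken from \cite{IKS}.

\begin{asmp}\label{asmp}
If $I=\nn$, there are $M\in\nn$, $\gamma_1>0$ and $\gamma_2\in\rr$ such that $(\delta_j,\sigma_j)=(\delta_M,\sigma_M)$ for $j\ge M$, and $X_i(0)\ge\gamma_1i+\gamma_2$ for all $i$.
\end{asmp}

We regard $\sigma$ as a point of $(0,\infty)^n$ or of $(0,\infty)^M$. In both cases \eqref{sde} has a weak solution on $[0,\infty)$, unique in law; see \cite{BP} and \cite[Section 2]{IKS}. We write $\tau_m$ for the first time at which $m$ particles share a position, and call a rank $j$ \emph{interior} if $j-1,j+1\in I$.

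\begin{defn}
A \emph{solution on $[0,S]$}, for a stopping time $S$, is a continuous adapted process, stopped at $S$, which satisfies \eqref{sde} up to that time. It is \emph{strong} if the filtration can be taken to be the augmented filtration of $W$.
\end{defn}

\textsc{Ichiba, Karatzas \& Shkolnikov} \cite[Theorem 2]{IKS} proved that \eqref{sde} has a unique strong solution up to $\tau_3$. They also showed that the following condition is necessary for $\tau_3=\infty$ to hold almost surely. \textsc{Sarantsev} \cite{S1,S2} later proved it sufficient.

\begin{cond}\label{concave}
$\sigma_{j-1}^2+\sigma_{j+1}^2\le2\sigma_j^2$ for every interior rank $j$.
\end{cond}

When Condition \ref{concave} fails, it was conjectured in \cite[Remark 1]{IKS} that there is no strong solution beyond $\tau_3$. We show that this is false for some variances and true for others. To describe the latter, put $d_j=\sigma_{j-1}^2\sigma_j^2+\sigma_j^2\sigma_{j+1}^2+\sigma_{j-1}^2\sigma_{j+1}^2$ and
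\begin{equation}\label{alpha}
\vartheta_j^\pm=\arctan\frac{\sigma_{j\pm1}^2-\sigma_j^2}{2\sqrt{d_j}},\qquad
\xi_j=\arctan\frac{\sqrt{d_j}}{\sigma_j^2},\qquad
\alpha_j=\frac{\vartheta_j^-+\vartheta_j^+}{\xi_j}.
\end{equation}
This is the exponent of \textsc{Varadhan \& Williams} \cite{VW} for the two gaps next to rank $j$. It is positive exactly when Condition \ref{concave} fails at $j$.

\begin{thm}\label{thm1}
There is an absolute constant $\eps_0>0$ for which the following statements hold, whatever the drifts.
\begin{enumerate}
\item[(i)] Suppose that
\begin{equation}\label{near}
\sigma_{j-1}^2+\sigma_{j+1}^2\le(2+\eps_0)\,\sigma_j^2\qquad\text{for every interior rank } j.
\end{equation}
Then strong existence and pathwise uniqueness hold for \eqref{sde} up to $\tau_4$. In particular, for $n=3$ they hold on $[0,\infty)$.
\item[(ii)] For each $n$, and for each $M$ when $I=\nn$, there is an open set $\mathcal O$ which contains every $\sigma$ satisfying Condition \ref{concave}, and on which \eqref{sde} has a pathwise unique strong solution on $[0,\infty)$.
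\end{enumerate}
\end{thm}

Let $\mathcal Z_j$ be the set of times at which the particles of ranks $j-1,j,j+1$ share a position that no other particle occupies.

\begin{thm}\label{thm2}
Suppose that $\alpha_j>2/3$ for some interior rank $j$, and let the drifts be arbitrary. Then every strong solution on an interval $[0,S]$ satisfies $\mathcal Z_j\cap[0,S)=\emptyset$ almost surely. For every $T>0$, strong existence and pathwise uniqueness both fail on $[0,T]$.
\end{thm}

\begin{rmk}
For $n=3$ and $(\sigma_1^2,\sigma_2^2,\sigma_3^2)=(1,1,1+\eps_0)$, triple collisions occur with positive probability and the solution is nevertheless strong for all times. Since $\mathcal O$ contains a neighborhood of $(1,\dots,1)$, there is an open set of such counterexamples for every $n\ge3$, and for every $M\ge2$.

On the other hand, $(\sigma_1,\sigma_2,\sigma_3)=(5,1,1)$ gives $\alpha_2=0.72\ldots$. Here the strong solution of \cite{IKS} cannot be continued past $\tau_3$, even on an event of small probability.

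We have not computed $\eps_0$, and we do not claim that $2/3$ is optimal. The parameters covered by neither theorem remain open. \hfill$\Box$
\end{rmk}

The question treated here is recorded as open in \cite{IS}; see \cite{GK} for a recent account. The closest earlier work is that of \textsc{Ichiba \& Karatzas} \cite{IK} on three particles with $\sigma_2=0$. Their Theorem 3.1 states that this degenerate system ceases to be strong at $\tau_3$, and they conjecture the same for general systems. The results of \textsc{Banerjee, Budhiraja \& Rudzis} \cite{BBR} concern the reflected equations for the ordered particles, which are driven by different Brownian motions.

Several of our tools come from elsewhere. The case $n=2$ is due to \textsc{Fernholz, Ichiba, Karatzas \& Prokaj} \cite{FIKP}, see also \cite{Pr}; we revisit it with the local time method of \textsc{Le Gall} \cite{LG}. The functions $\Phi$ and $h$ in Section \ref{sec3} are those of \cite{VW}. \textsc{Bass \& Burdzy} \cite{BB} compare two solutions along successive visits to the sides of a quadrant, in order to prove non-uniqueness for a reflected equation. The proof of Theorem \ref{thm2} uses the idea of \textsc{Tsirelson} \cite{Ts} of perturbing the noise and examining the local time at the singular point. That theorem was suggested by the equation on a star graph of \textsc{Hajri \& Raimond} \cite{HR}, which is formally the case $\sigma_2=\sigma_3=0$ and has no strong solution.

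\medskip
\noindent{\it Preview:} Section \ref{sec2} contains estimates for the difference of two solutions. Section \ref{sec3} excludes quadruple collisions for $\sigma$ near the concave sequences. Theorem \ref{thm1} is proved in Section \ref{sec4}. Its main ingredient is that alternating collisions of the upper and the lower pair decrease, on average, the logarithm of the distance between two nearby solutions. Theorem \ref{thm2} is proved in Section \ref{sec5}. There the main ingredient is that, without drifts, every power greater than $2/3$ of this distance is a submartingale.

\section{Preliminaries}\label{sec2}

Filtrations satisfy the usual conditions. When an argument begins at a stopping time, we shift that time to $0$ and condition on the past. Put $\bar\delta=\max_j|\delta_j|$. \emph{Rescaling by $\ell$} means passing to $X(\ell^2t)/\ell$, which solves \eqref{sde} with drifts $\ell\delta_j$. By the occupation time formula, the times at which two particles coincide form a Lebesgue null set.

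For a finite system, let $\Pi$ be the orthogonal projection onto $\{x:\sum x_i=0\}$, and put
\[
V=\Pi X,\qquad Y_j=X_{(j+1)}-X_{(j)}.
\]
A \emph{total collision} is a zero of $V$. The ordered particles satisfy
\[
\dd X_{(j)}=\delta_j\,\dd t+\sigma_j\,\dd\beta_j+\dd K_{j-1}-\dd K_j .
\]
Here the $\beta_j$ are independent Brownian motions, $K_0=K_n=0$, and $K_j$ is continuous, nondecreasing and flat off $\{Y_j=0\}$; see \cite{BFK,IPBKF}. This follows from Tanaka's formula applied to $X_{(1)}+\dots+X_{(j)}=\min_{|J|=j}\sum_{i\in J}X_i$, so it also holds for solutions on $[0,S]$. Thus a smooth function $f$ of the ordered configuration has finite variation part
\begin{equation}\label{ito}
(\LL f+\delta\cdot\nabla f)\,\dd t+\sum_j(\partial_{j+1}-\partial_j)f\;\dd K_j,\qquad \LL=\frac12\sum_j\sigma_j^2\partial_j^2 .
\end{equation}

A set of particles is \emph{isolated} during a time interval if it occupies consecutive ranks and meets no other particle. It then solves a finite system of the form \eqref{sde}, with the coefficients of those ranks. A \emph{cluster} at time $t$ is a maximal set of particles with a common position. When $I=\nn$, Doob's inequality and the Borel--Cantelli lemma give $\inf_{t\le T}X_i(t)\to\infty$ as $i\to\infty$, for every $T$. So in all cases, each cluster is finite and is isolated during a neighborhood of $t$.

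We shall use the support theorem for It\^o processes \cite[Theorem I.8.5]{Ba} in the following form. The stopping time is accommodated by continuing the process with Brownian increments.

\begin{prop}\label{support}
Let $Z$ be an It\^o process in $\rr^d$ on $[0,S]$, with drift bounded by $\Lambda$ and with the eigenvalues of its covariance rate in $[\Lambda^{-1},\Lambda]$. Let $\gamma$ be a $\Lambda$-Lipschitz path with $\gamma(0)=Z(0)$, and let $r>0$. Then
\[
\PP\big(|Z(t)-\gamma(t)|<r\text{ for all }t\le1\wedge S\big)\ge c(d,\Lambda,r)>0 .
\]
\end{prop}

We also need an elementary fact about a continuous process $Z\ge0$ with integrable supremum.
\begin{itemize}
\item[(S)] If $Z$ is a local submartingale on every stochastic interval on which it is positive, then $Z$ is a submartingale.
\end{itemize}
To see this, split time at the successive visits of $Z$ to $r/2$ and $r$. This shows that $(Z-r)^+$ is a submartingale, and we let $r\downarrow0$.

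\medskip
Now let $X,X'$ solve the same finite system on $[0,S]$, in a common filtration. We allow different driving motions $W,W'$, provided that
\[
\dd\langle W_i,W'_k\rangle=\one_{\{i=k\}}\varrho_i(t)\,\dd t,\qquad 0\le\varrho_i\le1.
\]
Primes mark the quantities that belong to $X'$. Put
\[
D=X-X',\qquad\Delta=|\Pi D|,\qquad a_i=\sigma_{r_i}-\sigma_{r_i'},\qquad b_i=\delta_{r_i}-\delta_{r'_i},
\]
\[
A(t)=\sum_{i<j}\int_0^{t\wedge S}\frac{\one_{\{(X_i-X_j)(X_i'-X_j')<0\}}}{|D_i-D_j|}\,\dd s ,
\]
with $0/0=0$. The products $\bar\delta A$ and $\bar\delta|V|$ are unchanged by rescaling. Since $|D_i-D_j|\le\sqrt2\Delta$,
\begin{equation}\label{differ}
\one_{\{r\ne r'\}}\,\dd t\le\sqrt2\,\Delta\,\dd A .
\end{equation}

\begin{lemma}\label{legall}
We have $\EE A(t)\le C(\sqrt t+\bar\delta t)$. The constant depends only on $n$, an upper bound for the $\sigma_j$, and a lower bound for $\min_{k\ne l}(\sigma_k^2+\sigma_l^2)$.
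\end{lemma}

\begin{proof}
Fix $i<j$, and put $U=X_i-X_j$ and $U^\lambda=\lambda U+(1-\lambda)U'$ for $0\le\lambda\le1$. As $\dd\langle U,U'\rangle\ge0$, we have $\dd\langle U^\lambda\rangle\ge c\,\dd t$. By Tanaka's formula, the expected local time of $U^\lambda$ at any level is at most $C(\sqrt t+\bar\delta t)$. Therefore
\[
\EE\int_0^{t\wedge S}\int_0^1\frac1{2r}\one_{\{|U^\lambda|\le r\}}\,\dd\lambda\,\dd s\le C(\sqrt t+\bar\delta t).
\]
When $UU'<0$, the inner integral tends to $1/|U-U'|$ as $r\downarrow0$. Apply Fatou's lemma.
\end{proof}

For $n=3$ put $N_k=\big(\sum_i(D_i-D_k)^2\big)^{1/2}$. We have $N_k^2=\Delta^2+3(\Pi D)_k^2$ and $|V|^2=\frac23(Y_1^2+Y_1Y_2+Y_2^2)$, and ordering a vector is a $1$-Lipschitz map. Hence
\begin{equation}\label{geom}
\Delta\le N_k\le\sqrt3\,\Delta,\qquad Y_1\vee Y_2\ge|V|/\sqrt2,\qquad|Y_j-Y'_j|\le\sqrt2\,\Delta .
\end{equation}

\begin{lemma}\label{pair}
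Let $W=W'$ and let $S$ be bounded. Suppose that during $[0,S)$ the pair $\{i,j\}$ is isolated, and occupies the same two ranks, in $X$ and in $X'$.
\begin{enumerate}
\item[(a)] If $G=D_i-D_j$ vanishes at some time, then $D_i$ and $D_j$ are constant from that time until $S$.
\item[(b)] Let $n=3$, let $k$ be the third index, and suppose that $\Delta(0)>0$ and $\bar\delta A(S)\le\eps\le1$. Then
\[
Z=(D_i+D_j-2D_k)+\sqrt{-1}\,(D_i-D_j)
\]
satisfies $|Z|^2=2N_k^2>0$ on $[0,S]$, and stays in the closed upper or in the closed lower half-plane. There is a complex martingale $\mathcal M$, with $\mathcal M(0)=0$, such that
\[
\Big|\log\frac{Z(t)}{Z(0)}-\mathcal M(t)\Big|\le C\eps,\qquad|\mathrm{Im}\,\mathcal M|\le C,\qquad\EE\exp\big(c\sup|\mathcal M|\big)\le C .
\]
Here the logarithm is continuous in $t$, and $c,C>0$ are absolute constants.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator that $i$ and $j$ are in opposite orders in $X$ and $X'$. For almost every time, $a_j=-a_i$ and $b_j=-b_i$, and these numbers vanish unless $\chi=1$. Also $\chi\,\dd t\le|G|\,\dd A$.

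(a) By Lemma \ref{legall}, $\int\one_{\{G>0\}}G^{-1}\dd\langle G\rangle<\infty$. By the occupation time formula, the right local time of $G$ at $0$ therefore vanishes. Tanaka's formula now shows that $e^{-4\bar\delta A}|G|$ is a nonnegative local supermartingale. So $G$ is absorbed at $0$, and from then on $\chi=0$.

(b) The formula for $|Z|^2$ is immediate, and the statement about half-planes follows from (a). The process $D_k$ is constant. So the martingale part of $\dd Z$ is
\[
a_i(\dd W_i-\dd W_j)+\sqrt{-1}\,a_i(\dd W_i+\dd W_j),
\]
which is conformal. The finite variation part is at most $C\bar\delta|Z|\,\dd A$ in modulus. Up to the first zero of $Z$, It\^o's formula thus gives the first bound, with a conformal local martingale $\mathcal M$. The second bound holds because $Z$ stays in a half-plane. Hence $\mathcal M$ is a time change of a planar Brownian motion, run no longer than its exit time from a fixed strip. This gives the third bound, and shows that $Z$ does not reach $0$.
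\end{proof}

\section{Triple and quadruple collisions}\label{sec3}

Let $\fa,\fb>0$ and $0<\fr<1$, and put $Q=\fb u^2+\fr(\fa+\fb)uv+\fa v^2$. On $[0,\infty)^2\setminus\{0\}$ define $\Phi$ by $\Phi(1,1)=0$ and
\begin{equation}\label{Phi}
\nabla\Phi=\frac12\nabla\log Q+\frac{\fr(\fb-\fa)}2\,\frac{(-v,u)}Q=\frac{(\fb u+\fr\fa v,\ \fa v+\fr\fb u)}Q .
\end{equation}
The field $(-v,u)/Q$ is a gradient because $Q$ is homogeneous of degree two. We have $\Phi(\ell u,\ell v)=\Phi(u,v)+\log\ell$, both partial derivatives are positive, and
\begin{equation}\label{Phi1}
\Phi_u-\fr\Phi_v=(1-\fr^2)\,\fb u/Q,\qquad\Phi_v-\fr\Phi_u=(1-\fr^2)\,\fa v/Q,
\end{equation}
\begin{equation}\label{Phi2}
\fa\,\Phi_{uu}-\fr(\fa+\fb)\,\Phi_{uv}+\fb\,\Phi_{vv}=0 .
\end{equation}
To check \eqref{Phi2}, apply its symmetric coefficient matrix to the two summands in \eqref{Phi}. The results are constant multiples of $(u,v)/Q$ and $(-Q_v,Q_u)/Q$, and both fields have divergence zero.

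\begin{prop}\label{total}
Consider $m$ particles with $V(0)\ne0$, solving \eqref{sde} on $[0,S]$. Almost surely there is no total collision in each of the following cases.
\begin{enumerate}
\item[(a)] $m=3$ and Condition \ref{concave} holds.
\item[(b)] $m\ge4$ and $\sigma$ lies in a sufficiently small neighborhood of a given vector satisfying Condition \ref{concave}.
\item[(c)] $(m-1)\min_j\sigma_j^2\ge2\max_j\sigma_j^2$.
\end{enumerate}
\end{prop}

Part (a) is contained in \cite{VW,S1}, and (c) is the criterion of \cite{IS}. Related conditions are given in \cite{BS}. What we need from (b) is its stability under perturbation.

\begin{proof}
By Girsanov's theorem we may take the drifts to be zero. It suffices to find a function which differs from $\log|V|$ by a bounded amount and is a local submartingale before the first total collision. Indeed, a continuous local martingale on a stochastic interval cannot tend to $-\infty$.

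In case (c), $\log|V|$ itself will do. The covariance rate of $V$ has trace $\frac{m-1}m\sum\sigma_j^2$, which is at least twice its largest eigenvalue.

Suppose next that Condition \ref{concave} holds. For $x_1\le\dots\le x_m$ put
\[
k=m-2,\qquad\bar x=\frac1k\sum_{j=2}^{m-1}x_j,\qquad u=\bar x-x_1,\qquad v=x_m-\bar x,\qquad g=\frac1{k^2}\sum_{j=2}^{m-1}\sigma_j^2 .
\]
Let $f(x)=\Phi(u,v)$, with $\fa=\sigma_1^2+g$, $\fb=\sigma_m^2+g$ and $\fr=2g/(\fa+\fb)$. Then $\LL f=0$ by \eqref{Phi2}. Concavity gives $\sigma_1^2+\sigma_m^2\le2kg$, that is, $\fr\ge1/(k+1)$. Writing $\ell=x_m-x_1$, we obtain from \eqref{Phi1}
\begin{equation}\label{slack}
(\partial_2-\partial_1)f=\frac{k+1}k\Big(\Phi_u-\frac{\Phi_v}{k+1}\Big)\ge\frac{cu}{\ell^2},\qquad(\partial_m-\partial_{m-1})f\ge\frac{cv}{\ell^2}.
\end{equation}
Also $(\partial_{j+1}-\partial_j)f=0$ for $2\le j\le m-2$. In view of \eqref{ito}, this proves (a).

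For (b), put $w=(x_{m-1}-x_2)/\ell\in[0,1]$ and $f_0=\cosh(\lambda w)$. Since $\partial_2w=-1/\ell$ and $|\LL w|\le C\ell^{-2}$, we can fix $\lambda$ so large that $\LL f_0\ge\ell^{-2}$. For $2\le j\le m-2$ we have $(\partial_{j+1}-\partial_j)f_0\ge0$. Moreover $|\nabla f_0|\le Cw/\ell$, while $u,v\ge w\ell/k$. So by \eqref{slack}, for a small $\mu>0$,
\[
(\partial_{j+1}-\partial_j)(f+\mu f_0)\ge0\quad\text{for all }j,\qquad\LL(f+\mu f_0)\ge\mu\ell^{-2}.
\]
The second derivatives of $f+\mu f_0$ are $O(\ell^{-2})$. Hence this same function satisfies $\LL(f+\mu f_0)\ge0$ for all nearby variances.
\end{proof}

Now let $n=3$ and $\alpha=\alpha_2>0$, and drop the index $2$ in \eqref{alpha}. The gap process $Y$ has variances $\sigma_1^2+\sigma_2^2$ and $\sigma_2^2+\sigma_3^2$, covariance $-\sigma_2^2$, and reflection vectors $(2,-1)$ and $(-1,2)$. A linear map that makes the covariance matrix the identity sends the quadrant to a wedge of angle $\xi$. It sends the reflection vectors to vectors making angles $\vartheta^-$ and $\vartheta^+$ with the inward normals, counted as positive towards the vertex. Take polar coordinates $(r,\varphi)$ in the wedge, with $\varphi=0$ on the side $Y_1=0$, and put, as in \cite{VW},
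\[
h=r^\alpha\cos(\alpha\varphi-\vartheta^-).
\]
This function is harmonic, and its derivative along the reflection vector vanishes on each side. The argument of the cosine stays between $-\vartheta^-$ and $\vartheta^+$. Consequently,
\begin{equation}\label{h}
c|V|^\alpha\le h(Y)\le C|V|^\alpha,
\end{equation}
and for zero drifts $h(Y)$ is a local martingale as long as $V\ne0$.

The next statement is a small-time version of the result on the presence of triple collisions in \cite{IKS}.

\begin{prop}\label{occur}
If $\alpha_j>0$, then $\PP(\mathcal Z_j\cap[0,T)\ne\emptyset)>0$ for every $T>0$ and every solution on $[0,T]$ with the initial positions of Section 1.
\end{prop}

\begin{proof}
Let $J=\{j-1,j,j+1\}$ and $0<s<u<T$. Make an equivalent change of measure under which each $X_i$, $i\in J$, has drift $(X_j(0)-X_i(0))/s$ on $[0,s]$ and no drift on $[s,u]$. The other coefficients are unchanged. By Doob's inequality and Assumption \ref{asmp}, we can fix $u$ so small that, for every $s<u$, the set $J$ is isolated during $[0,u]$ with probability at least $1/2$.

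Let $V$ refer to the three particles in $J$. Then $\EE|V(s)|^2\le Cs$. Starting at time $s$, wait until $V=0$, or $|V|\ge s^{1/4}$, or $J$ ceases to be isolated, or time $u$ is reached. By \eqref{h} and the maximal inequality for $h(Y)$, the second alternative has probability tending to $0$ with $s$. So does the fourth, since It\^o's formula for $|V|^2$ bounds the expected wait by $Cs^{1/2}$. For small $s$, therefore, $V$ vanishes with positive probability while $J$ is still isolated.
\end{proof}

\section{Strong solutions through triple collisions}\label{sec4}

Almost all of the work for Theorem \ref{thm1} concerns three particles. Larger systems are then handled one cluster at a time.

\subsection{Systems with three particles}

\begin{prop}\label{three}
There is an absolute constant $\eps_0>0$ with the following property. If $n=3$ and $2\sigma_2^2<\sigma_1^2+\sigma_3^2\le(2+\eps_0)\sigma_2^2$, then strong existence and pathwise uniqueness hold on $[0,\infty)$, for all drifts and all initial distributions on $\rr^3$.
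\end{prop}

After multiplying $X$ by $\pm1/\sigma_2$, we may assume that
\[
\sigma_2=1,\qquad2<\sigma_1^2+\sigma_3^2\le2+\eps,\qquad\kappa:=|\sigma_3-\sigma_2|\ge|\sigma_2-\sigma_1|,
\]
where $\eps\le1$ will be chosen last. Then $0<\kappa\le1$, all the $\sigma_j$ are at most $2$, and two of them are at least $1$. So the planar process $V$ is uniformly elliptic, and Lemma \ref{legall} holds, with absolute constants. Throughout this subsection $c$ and $C$ are absolute; in particular, they do not depend on $\kappa$ or $\eps$.

Let $X,X'$ be solutions on $[0,\infty)$ with the same $W$, such that $X(0)=X'(0)$ and $V(0)=0$. Our aim is to show that they agree for a positive time. Let $\eta>0$ be a small constant, to be fixed below. Choose $r_0\in(0,1]$ with $\bar\delta r_0\le\eps\eta\kappa^2$, and put
\[
\theta=\inf\{t:\ t+|V(t)|+|V'(t)|+A(t)\ge r_0\}\in(0,1].
\]

Take $\fa=\sigma_1^2+1$, $\fb=\sigma_3^2+1$ and $\fr=1/2$ in \eqref{Phi}. Let $\rho=\exp\Phi(Y_1,Y_2)$, with $\rho=0$ when $V=0$. Then $c|V|\le\rho\le C|V|$. For $f=\log\rho$, the reflection terms in \eqref{ito} vanish by \eqref{Phi1}, and $|\LL f|\le C\eps|V|^{-2}$ by \eqref{Phi2}. Before $\theta$, and as long as $V\ne0$, we thus have
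\begin{equation}\label{logrho}
\dd\log\rho=\dd\mathcal N+O(\eps)\,\dd H,\qquad c\,\dd H\le\dd\langle\mathcal N\rangle\le C\,\dd H,\qquad\dd H=|V|^{-2}\dd t,
\end{equation}
where $\mathcal N$ is a local martingale.

Let $N=N_k$, where $k$ is the index of the currently lowest particle of $X$, and put
\[
\zeta=\frac N{\eta\kappa^2\rho},\qquad m=\max(N,\ \eta\kappa^2\rho).
\]
We take $\eta$ so small that $\zeta\le1$ implies $\Delta\le|V|/100$. Call the two solutions \emph{aligned} at a given time if $\Delta>0$, $\zeta\le1$ and $Y_2\wedge Y_2'=0$. For exponents $0<p\le q\le1/2$, define
\[
F=\begin{cases}0&\text{if $t\ge\theta$ or $\Delta=0$},\\ N^p\zeta^q&\text{if $t<\theta$ and the solutions are aligned},\\ m^p&\text{otherwise.}\end{cases}
\]
Before $\theta$ we have $\Delta\le1$ and $\rho\le C$, so that
\begin{equation}\label{Fbounds}
c\,\Delta^{p+q}\le F\le m^p\le C(|V|+|V'|)^p .
\end{equation}

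\begin{lemma}\label{step}
There are absolute constants $\eta,p,q,c_*>0$ such that the following holds for all $\eps$ below an absolute constant. For every stopping time $T\le\theta$ there is a stopping time $S\in[T,\theta]$ such that, on $\{F(T)>0\}$,
\[
\EE[F(S)\,|\,\FF_T]\le(1-c_*)F(T),\qquad\EE\Big[\sup_{[T,S]}\Delta^{p+q}\,\Big|\,\FF_T\Big]\le CF(T).
\]
\end{lemma}

\begin{proof}
Shift $T$ to $0$. In Steps A--D the solutions are aligned at time $0$. There we rescale so that $|V(0)|=1$, which makes $\bar\delta\le\eps$, and we label the lowest particle $1$. Within this proof, $c$ and $C$ do not depend on $\eta$, $p$ or $q$.

\medskip
\noindent{\bf Step A: a cycle of collisions.} Define
\begin{gather*}
S_1=\inf\{t:\ Y_1=Y_2\},\qquad S_2=\inf\{t\ge S_1:\ Y_2\wedge Y_2'=0\},\\
S_*=\inf\{t:\ \Delta\ge|V|/10\},\qquad S=S_2\wedge S_*\wedge\theta .
\end{gather*}
Before $S_1\wedge S_*$, \eqref{geom} gives $Y_1\ge|V|/\sqrt2>\sqrt2\Delta$. So particle $1$ is strictly lowest in both solutions. If $S_1<S_*$, both gaps exceed $\sqrt2\Delta$ at $S_1$. The two solutions then have the same strict order at $S_1$, and the particle which is highest at $S_1$ stays strictly highest in both until $S_2>S_1$.

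Lemma \ref{pair}(b) therefore applies on $[0,S_1\wedge S]$ and on $[S_1\wedge S,S]$. Let $\mathcal M_1$ and $\mathcal M_2$ be the terminal values of the two martingales. They have mean zero and bounded exponential moments of some absolute order. By \eqref{geom}, $\Delta>0$ on $[0,S]$, and
\begin{equation}\label{supDelta}
\EE\sup_{[0,S]}\big(\Delta/\Delta(0)\big)^c\le C .
\end{equation}
In particular $|V|\ge10\Delta>0$ on $[0,S]$.

Let $\mathcal T$ be the event that, during $[0,1]$, the process $V$ stays within $1/100$ of the path that goes once around the unit circle at constant speed, starting from $V(0)$. By Proposition \ref{support}, $\PP(\mathcal T)\ge c$.

Measure angles from the ray on which particle $1$ is lowest and $Y_2=0$. The point $V(0)$ is within $1^\circ$ of this ray. Particle $1$ is lowest for angles between $\pm60^\circ$, and the nearest rays on which $Y_1=Y_2$ are at $\pm30^\circ$. Also, $Y_2/(\sqrt2|V|)$ is the sine of the angular distance to $\{0^\circ,\pm120^\circ\}$. On $\mathcal T$, therefore, $S_1$ occurs at angle $30^\circ$, and $S_2$ occurs no later than the passage through $120^\circ$. If in addition $S_2<S_*$, then $Y_2\le\sqrt2|V|/10$ at $S_2$, so the angle at $S_2$ is within $6^\circ$ of $120^\circ$. We conclude that
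\begin{equation}\label{change}
\text{on $\mathcal T\cap\{S_2<S_*\}$, particle $1$ is not the lowest particle of $X(S_2)$.}
\end{equation}
On $\mathcal T\cap\{S=S_*\}$ we have $\Delta(S)\ge1/11$, whereas $\Delta(0)\le C\eta$. By \eqref{supDelta},
\begin{equation}\label{bad1}
\PP(\mathcal T\cap\{S=S_*\})\le C\eta^c .
\end{equation}

The same turn around the origin, suitably rescaled, can be made from any stopping time before $S$. With conditional probability at least $c$, it ends the cycle while $H$ increases by at most $2$. So the total increment of $H$ over $[0,S]$ has an exponential tail. By \eqref{logrho}, the variable $\Upsilon=\log(\rho(S)/\rho(0))$ satisfies
\begin{equation}\label{Upsilon}
|\EE\Upsilon|\le C\eps,\qquad\EE e^{c|\Upsilon|}\le C .
\end{equation}

\medskip
\noindent{\bf Step B: the upper pair.} We show that $D_2$ and $D_3$ are likely to become equal early in the cycle. Put $U=X_3-X_2$ and $G=U-U'$. Then $|G(0)|\le C\eta\kappa^2<\kappa^2$ for small $\eta$. Let $S_0$ be the first time at which
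\[
G=0,\qquad\text{or}\qquad|G|=\kappa^2,\qquad\text{or}\qquad|V-V(0)|\vee|V'-V'(0)|=1/50 .
\]
Up to $S_0$ we have $\Delta\le0.05$, $|V|\ge0.98$ and $Y_2\le0.03\sqrt2$. So neither $S_1$ nor $S_*$ has occurred by then. We claim that
\begin{equation}\label{bad2}
\PP(G(S_0)\ne0)\le C\eta\log(1/\eta).
\end{equation}

By symmetry we may assume $G(0)>0$. Let $\chi=\one_{\{U'<0<U\}}$. Before $S_0$ we have $\dd\langle G\rangle=2\kappa^2\chi\,\dd t$, and the drift of $G$ is at most $C\eps\chi$. Put $g=G/\kappa^2$. By It\^o's formula, the drift of $g\log(e/g)$ is at most
\[
\frac\chi G\Big(-1+C\eps\,g\log\frac1g\Big)\le-\frac\chi{2G}.
\]
Next consider the norm $\psi(u,u')=\int_0^1|\lambda u+(1-\lambda)u'|\,\dd\lambda$ on $\rr^2$. It equals $|u+u'|/2$ when $uu'\ge0$, and $(u^2+u'^2)/(2|u-u'|)$ when $uu'<0$. Away from the origin it has a bounded, locally Lipschitz gradient. Its Hessian vanishes for $uu'>0$, and is $O(1/|u-u'|)$ for $uu'<0$. Since $(U,U')$ spends no time on the axes, It\^o's formula applies after mollification. It bounds the drift of $\psi(U,U')$ by $C\chi/G+C\eps$.

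For a small absolute $c_0>0$, the bounded process
\[
J=g\log(e/g)+c_0\,\psi(U,U')\ge0
\]
thus has drift at most $C\eps$ before $S_0$. Since $U(0)U'(0)=0$, we have $J(0)\le C\eta\log(1/\eta)$. On the other hand, $U^2$ has drift at least $1-C\eps$, and $U^2\le C|U|\le CJ$. Therefore
\[
c\,\EE(S_0\wedge t)\le\EE J(S_0\wedge t)\le J(0)+C\eps\,\EE(S_0\wedge t).
\]
For small $\eps$ this gives $\EE S_0+\EE J(S_0)\le CJ(0)$. On $\{G(S_0)=\kappa^2\}$ we have $J(S_0)\ge1$. The probability that $V$ or $V'$ has moved by $1/50$ at time $S_0$ is at most $C\,\EE S_0$, by It\^o's formula for the squared displacement. This proves \eqref{bad2}.

\medskip
\noindent{\bf Step C: the lower pair.} Suppose that $S_1<S$ and $G(S_0)=0$. By Lemma \ref{pair}(a), $D_2=D_3$ at $S_1$. Label the particles in their order at $S_1$. The process of Lemma \ref{pair}(b) on $[S_1,S]$ is
\[
Z=(D_1+D_2-2D_3)+\sqrt{-1}\,(D_1-D_2),
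\]
and $Z(S_1)$ is a real multiple of $1+\sqrt{-1}$. So $\varphi=\arg(Z(S)/Z(S_1))$ lies in $[-\pi/4,3\pi/4]$. We have $D_1-D_3=(\mathrm{Re}\,Z+\mathrm{Im}\,Z)/2$ and $D_2-D_3=(\mathrm{Re}\,Z-\mathrm{Im}\,Z)/2$. Hence, at time $S$,
\[
\frac{N_1^2}{N_3^2}=f_+(\varphi),\qquad\frac{N_2^2}{N_3^2}=f_-(\varphi),\qquad\text{where}\quad f_\pm(\varphi)=\frac32+\sin2\varphi\pm\frac12\cos2\varphi .
\]
We claim that, for some absolute $c_1>0$,
\begin{equation}\label{elementary}
f_+(\varphi)\le2e^{\varphi},\qquad f_-(\varphi)\le2e^{\varphi-2c_1},\qquad-\pi/4\le\varphi\le3\pi/4 .
\end{equation}
Write $f_+=2+\sin2\varphi-\sin^2\varphi$. For $\varphi>0$ this is at most $2+2\varphi<2e^\varphi$. For $\varphi=-s$ with $0<s\le\pi/4$,
\[
f_+\le2-2s+\tfrac43s^3-\tfrac34s^2<2-2s+s^2-\tfrac13s^3\le2e^{-s}.
\]
So the first inequality holds, and is strict except at $0$. Next, $f_-\le f_+$ for $|\varphi|\le\pi/4$, and $f_-(0)=1$. For $\varphi\ge\pi/4$ we have $f_-\le3<2e^{\pi/4}$. Thus $f_-<2e^\varphi$ on the whole compact interval, which proves \eqref{elementary}.

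At $S_1$ we have $N^2=N_1^2=2N_3^2$. At $S$, the lowest particle of $X$ is $1$ or $2$. Since $|Z|^2=2N_3^2$, \eqref{elementary} yields
\begin{equation}\label{gain}
\log\frac{N(S)}{N(S_1)}\le\log\Big|\frac{Z(S)}{Z(S_1)}\Big|+\frac\varphi2-c_1\one_{\{\text{particle $2$ is lowest in }X(S)\}} .
\end{equation}

\medskip
\noindent{\bf Step D: contraction over a cycle.} Let $\mathcal B$ be the union of the events in \eqref{bad1} and \eqref{bad2}. On $\{S<\theta\}$ we have
\[
\log\frac{N(S)}{N(0)}\le\Xi:=\mathrm{Re}\,\mathcal M_1+\mathrm{Re}\,\mathcal M_2+\tfrac12\mathrm{Im}\,\mathcal M_2+C\eps-c_1\one_{\mathcal T}+C\one_{\mathcal B}.
\]
On $\mathcal B$, this follows from Lemma \ref{pair}(b), the comparability of the $N_k$, and the boundedness of $\mathrm{Im}\,\mathcal M_2$. Off $\mathcal B$, if $S_1<S$, it follows from \eqref{gain} and \eqref{change}. Off $\mathcal B$, if $S\le S_1$, then $S=S_*$. In that case $\mathcal T$ does not occur, $\mathcal M_2=0$ and $N(S)=N_1(S)$, so the inequality holds again.

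We now fix $\eta$ so small that $\EE\Xi\le-c$ for all small $\eps$. Also $\EE e^{c|\Xi|}\le C$.

On $\{S<\theta\}$ we have $F(S)\le N(S)^p\zeta(S)^q$. Indeed, if $\zeta(S)\le1$, then $S\ne S_*$, so $S=S_2$ and the solutions are aligned. If $\zeta(S)>1$, then $F(S)=N(S)^p$. Using \eqref{Upsilon} and $e^x\le1+x+x^2e^{|x|}$, we find for small $q$ and all $p\in(0,q]$ that
\[
\EE\,\frac{F(S)}{F(0)}\le\EE\,e^{(p+q)\Xi-q\Upsilon}\le1-cq+Cq\eps+Cq^2 .
\]
Fix $q$ so small that the right-hand side is at most $1-cq/2$ for all small $\eps$, and that $2q$ is below the exponent in \eqref{supDelta}. This gives the first assertion of the lemma. The second follows from \eqref{supDelta} and \eqref{Fbounds}.

\medskip
\noindent{\bf Step E: solutions that are not aligned.} Now $F(0)=m(0)^p$. Rescale by $m(0)/(\eta\kappa^2)$. By the choice of $r_0$, we then have
\[
\bar\delta\le C\eps,\qquad\Delta(0)\le m(0)=\eta\kappa^2,\qquad|V(0)|+|V'(0)|\le C .
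\]
Put
\[
S=\inf\{t\ge1/2:\ Y_2\wedge Y_2'=0\}\wedge1\wedge\theta,\qquad\Delta^*=\sup_{[0,1\wedge\theta]}\Delta .
\]
We have $|a_i|\le2\kappa$. So \eqref{differ} and the Burkholder--Davis--Gundy inequality give
\[
\EE\Delta^*\le\Delta(0)+C\kappa\,\EE\big(\Delta^*A(1)\big)^{1/2}+C\eps\,\EE\Delta^*,
\]
where $A$ is counted from the new time origin. By Lemma \ref{legall} and the Cauchy--Schwarz inequality, $\EE\Delta^*\le C\kappa^2$. Consequently $R=\sup_{[0,S]}m/m(0)\ge1$ satisfies $\EE R\le C/\eta$.

We next find an event on which the solutions become aligned with $\zeta$ small. First, with probability at least $c$,
\begin{equation}\label{ordered}
X_2-X_1,\quad X_3-X_2,\quad X_2'-X_1',\quad X_3'-X_2'\quad\text{are all at least $1$ at time }1/2 .
\end{equation}
To prove this, suppose that $\sigma_3\ge1$, and change the measure so that $W$ has drift $\Lambda(-1,1,5)$. With new probability at least $1/2$, the martingale parts of $X$ and $X'$ are bounded on $[0,1/2]$ by a constant independent of $\Lambda$. Any two of the $\sigma_j$ have sum at least $1$. So on this event $X_2-X_1$ and $X_3-X_1$ are at least $\Lambda t-C$.

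For large $\Lambda$, particle $3$ is then not the lowest during $[1/4,1/2]$, and its diffusion coefficient there is at least $1$. The added drift of $X_3-X_2$ is thus at least $-2\Lambda$ on $[0,1/4]$, and at least $3\Lambda$ on $[1/4,1/2]$. The same holds for $X'$. So \eqref{ordered} holds on this event for a large absolute $\Lambda$. The Cauchy--Schwarz inequality transfers the lower bound to the original measure. If $\sigma_3<1$, then $\sigma_1>1$, and the mirror argument works with the drift $\Lambda(-5,-1,1)$.

By Markov's inequality, with probability at least $c$ we have \eqref{ordered} together with $|V(1/2)|\le C$ and $\Delta(\frac12\wedge\theta)\le C\kappa^2$. On this event consider the following path on $[1/2,1]$, starting at $X(1/2)$. It first lowers coordinate $1$ by a large amount $B$, and then raises coordinate $2$ until it exceeds coordinate $3$ by $1$. Let $\mathcal G$ be the event that, in addition, $V$ stays within $1/10$ of the projection of this path. By Proposition \ref{support}, $\PP(\mathcal G)\ge c(B)>0$.

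On $\mathcal G$, the difference $D$ is constant from time $1/2$ until the first tie in either solution. That tie occurs before time $1$, it is between particles $2$ and $3$, and at that moment $X_2-X_1\ge B$. So either $F(S)=0$, or $Y_2\wedge Y_2'=0$ and $\zeta\le C/(\eta B)$ at $S$. Fix $B$ so that $(C/(\eta B))^q\le1/2$. Then $F(S)\le m(S)^p/2$ on $\mathcal G$. As $R\ge1$, Jensen's inequality gives
\[
\EE\,\frac{F(S)}{F(0)}\le\EE R^p-\tfrac12\PP(\mathcal G)\le(C/\eta)^p-\tfrac12c(B).
\]
Fix $p\in(0,q]$ so small that $(C/\eta)^p\le1+c(B)/4$. This proves the first assertion. The second holds because $\Delta^{p+q}\le m^p$ in the original scale, and $\EE R^p\le2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
We continue with the two solutions started at a triple point. Let $T\le\theta$ be a stopping time, and let $T^\circ=\inf\{t\ge T:\Delta(t)=0\}\wedge\theta$. Starting from $T_0=T$, apply Lemma \ref{step} repeatedly to obtain $T_0\le T_1\le\cdots$, and keep the sequence constant once $F(T_k)=0$. Then $\EE[F(T_k)|\FF_T]\le(1-c_*)^kF(T)$, so $F(T_k)\to0$ almost surely. By \eqref{Fbounds} and the continuity of $\Delta$, we have $\lim T_k\ge T^\circ$. Summing the second estimate of the lemma over $k$, we get
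\begin{equation}\label{excursion}
\EE\Big[\sup_{[T,T^\circ]}\Delta^{p+q}\,\Big|\,\FF_T\Big]\le C\big(|V(T)|+|V'(T)|\big)^p\qquad\text{on }\{T<\theta\}.
\end{equation}

The process $\Delta$ cannot leave $0$ at a stopping time at which $V=V'\ne0$. Indeed, the clusters at such a time have at most two members, and Lemma \ref{pair}(a) applies.

Fix $r>0$, put $u_0=0$, and define
\[
v_k=\inf\{t\ge u_k:\ |V|\vee|V'|=r\},\qquad u_{k+1}=\inf\{t\ge v_k:\ V=V'=0\}.
\]
On $[u_k,v_k]$ we have $\Delta\le2r$. On $[v_k,u_{k+1}]$, the process $\Delta$ stays at $0$ once it gets there. Let $\nu$ be the number of indices $k$ with $v_k<\theta$. By \eqref{excursion},
\begin{equation}\label{sum}
\EE\sup_{[0,\theta]}\Delta^{p+q}\le(2r)^{p+q}+Cr^p\,\EE\nu .
\end{equation}

It remains to bound $\EE\nu$. By \eqref{logrho}, the finite variation part of $\rho^{p/2}$ is at least $\rho^{p/2}(cp^2-Cp\eps)\,\dd H$ while $\rho>0$. We now fix $\eps=\eps_0$ so small that this is nonnegative and Lemma \ref{step} applies. By (S), $\rho^{p/2}$ stopped at $\theta$ is a bounded submartingale, and so is $(\rho')^{p/2}$. During each interval $[u_k,v_k]$ one of these two processes rises from $0$ to at least $cr^{p/2}$. Doob's upcrossing inequality gives $\EE\nu\le Cr^{-p/2}$.

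Letting $r\downarrow0$ in \eqref{sum}, we find that $\Delta=0$ on $[0,\theta]$. The two solutions then have the same ranks, so $X=X'$ on $[0,\theta]$.

Finally, take any two solutions with the same initial value and the same $W$, and let $T=\inf\{t:X(t)\ne X'(t)\}$. We have shown that on $\{T<\infty\}$ they agree for a positive time after $T$, both when $V(T)\ne0$ and when $V(T)=0$. Hence $T=\infty$. Weak solutions exist by \cite{BP}, so strong existence follows from the Yamada--Watanabe theorem \cite[Section 5.3.D]{KS}.
\end{proof}

The uniqueness in Proposition \ref{three} also holds for solutions on $[0,S]$. Such a solution can be continued by the strong solution that starts from $X(S)$ and is driven by $W(S+\cdot)-W(S)$.

\subsection{Systems with finitely or infinitely many particles}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf Step 1.} Assume \eqref{near}. If Condition \ref{concave} holds at a rank $j$, then $\mathcal Z_j$ is almost surely empty. Indeed, a point of $\mathcal Z_j$ is a total collision of three particles that have been isolated since some rational time at which $V\ne0$. Proposition \ref{total}(a) excludes this for each of the countably many choices of time and particles.

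Let $X,X'$ be solutions on $[0,S]$ with the same initial positions and the same $W$, and let $T=\inf\{t:X(t)\ne X'(t)\}$. On $\{T<S\wedge\tau_4\}$, every cluster at time $T$ has at most three members. It stays isolated in both solutions for a positive time. During that time its two versions agree. This is clear for one particle, follows from Lemma \ref{pair}(a) for two, and follows from Proposition \ref{three} and the preceding paragraph for three. If $I$ is finite, this contradicts the definition of $T$.

If $I=\nn$, apply the argument to finitely many of the lowest clusters, which together contain at least $M$ particles. For a positive time these particles stay below all others in both solutions. During that time the remaining particles have the coefficients $\delta_M,\sigma_M$ in both solutions, so they agree as well.

In both cases $T\ge S\wedge\tau_4$, and by symmetry $T\ge S\wedge\tau_4'$. So $S\wedge\tau_4=S\wedge\tau'_4$, and the solutions agree up to that time.

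\medskip
\noindent{\bf Step 2.} Take a weak solution on $[0,\infty)$. The construction of Yamada and Watanabe, which applies also in the Polish space $C([0,\infty))^I$, provides two copies $X,X'$. They are conditionally independent given $W$, and solve \eqref{sde} in a common filtration. By Step 1, the pair $(X(\cdot\wedge\tau_4),\tau_4)$ is the same for both copies. It is therefore a measurable function of $W$. The increments of $W$ after time $t$ are independent of $\FF_t$. Hence $X(t\wedge\tau_4)$ and $\{\tau_4\le t\}$ are, up to null sets, measurable with respect to $W|_{[0,t]}$. This proves (i).

\medskip
\noindent{\bf Step 3.} Let $\sigma^0$ satisfy Condition \ref{concave}. In a neighborhood of $\sigma^0$, \eqref{near} holds and $\max\sigma_j/\min\sigma_j$ is bounded. So there is an $m_0$ such that, in this neighborhood, Proposition \ref{total}(c) applies to every block of more than $m_0$ consecutive ranks.

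There are only finitely many kinds of blocks with between $4$ and $m_0$ ranks. When $I=\nn$, this is because the coefficients are constant from rank $M$ on. After shrinking the neighborhood, Proposition \ref{total}(b) applies to all these blocks. Localizing at rational times as in Step 1, we see that almost surely no cluster has four or more members. Thus $\tau_4=\infty$. The union of these neighborhoods over all $\sigma^0$ is the set $\mathcal O$ required in (ii).
\end{proof}

\section{Failure of strong existence}\label{sec5}

In this section constants may depend on the coefficients of the system.

\subsection{Systems with three particles}

We allow additional randomness at time $0$. In the next subsection it will carry the noise of the other particles.

\begin{prop}\label{nopass}
Let $n=3$ and $\alpha=\alpha_2>2/3$. Let $\Theta$ be a random element of a Polish space, independent of $W$. Let $X$ be a solution on $[0,S]$, with $S\le1$, in the augmented filtration generated by $\Theta$ at time $0$ and by $W$. Then almost surely $V\ne0$ on $[0,S)$.
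\end{prop}

\begin{proof}
By restricting to events determined at time $0$, we may assume that $X(0)$ is bounded. Fix $\beta$ with $2/3<\beta<\alpha\wedge1$.

\medskip
\noindent{\bf Step A: local time at the triple point.} Let $\PP^0$ be the equivalent measure that removes the drifts. By \eqref{h} and (S), $h(Y)$ is a $\PP^0$-submartingale. Let $L$ be its continuous increasing part, with $L(0)=0$. It is constant after $S$, and flat off $\{V=0\}$.

Let $T$ be a stopping time. By \eqref{h}, the conditional $\PP^0$-expectation of $L(T+t)-L(T)$ is at most $Ct^{\alpha/2}$ if $V(T)=0$. By waiting for the next zero of $V$, the same bound holds without this restriction. Now use the identity
\[
(L(T+t)-L(T))^2=2\int_T^{T+t}(L(T+t)-L(s))\,\dd L(s).
\]
Taking optional projections shows that the conditional second moment is at most $Ct^\alpha$. By the Cauchy--Schwarz inequality, under the original measure,
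\begin{equation}\label{Lbound}
\EE[L(T+t)-L(T)\,|\,\FF_T]\le Ct^{\alpha/2}.
\end{equation}

It suffices to prove that $L(S)=0$. For then $h(Y)$ is a nonnegative $\PP^0$-martingale, and is absorbed at $0$. Since the zeros of $V$ in $[0,S]$ form a Lebesgue null set, there can be none before $S$.

\medskip
\noindent{\bf Step B: perturbing the noise.} Write $(X,S)=\Psi(\Theta,W)$ with $\Psi$ measurable. Enlarge the space and the filtration by an independent Brownian motion $\widetilde W$; this preserves \eqref{Lbound}. For $0<\mu<\min\sigma_j^2$, put
\[
\varrho_i=1-\frac\mu{\sigma_{r_i}^2},\qquad\dd W_i'=\varrho_i\,\dd W_i+\sqrt{1-\varrho_i^2}\;\dd\widetilde W_i,\qquad(X',S')=\Psi(\Theta,W').
\]
By L\'evy's theorem, $W'$ is a Brownian motion in the enlarged filtration, and so is independent of $\Theta$. Hence $X'$ is a solution on $[0,S']$ driven by $W'$, with $X'(0)=X(0)$.

As $\mu\downarrow0$, $W'\to W$ locally uniformly in probability, while the law of $(\Theta,W')$ does not change. By Lusin's theorem, $\Psi$ is continuous on compact sets of probability arbitrarily close to $1$. It follows that
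\begin{equation}\label{lusin}
\sup_t|X(t)-X'(t)|+|S-S'|\longrightarrow0\qquad\text{in probability.}
\end{equation}
This is where the assumption on the filtration is used. Put $\theta=S\wedge S'\wedge\inf\{t:\Delta(t)\ge1\}$. The constants below do not depend on $\mu$.

\medskip
\noindent{\bf Step C: an integral estimate.} Before $\theta$, the covariance rate of $\Pi D$ is
\[
\Gamma=\Pi\,\mathrm{diag}\big(a_i^2+2\mu\,\sigma_{r_i'}/\sigma_{r_i}\big)\,\Pi .
\]
Both solutions use the same three diffusion coefficients, so $a_1+a_2+a_3=0$. On the range of $\Pi$, the matrix $\Pi\,\mathrm{diag}(a_i^2)\,\Pi$ has trace $\frac23|a|^2$ and determinant
\[
\frac13\sum_{i<j}a_i^2a_j^2=\frac13\Big(\sum_{i<j}a_ia_j\Big)^2=\frac{|a|^4}{12}.
\]
Its eigenvalues are therefore $|a|^2/2$ and $|a|^2/6$. The vector $a$ takes finitely many values, and $\Gamma=2\mu\Pi$ when $a=0$. So in all cases the largest eigenvalue of $\Gamma$ satisfies $\lambda_{\max}\le(\frac34+C\mu)\,\mathrm{tr}\,\Gamma$. Since $\frac34(2-\beta)<1$, for small $\mu$ we get
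\[
\mathrm{tr}\,\Gamma-(2-\beta)\lambda_{\max}\ge c\,(|a|^2+\mu).
\]

Apply It\^o's formula to $(\Delta^2+z)^{\beta/2}$, where $0<z\le1$. The second-order term is at least $c(\Delta^2+z)^{\beta/2-1}(|a|^2+\mu)\,\dd t$. By \eqref{differ}, the term containing $b$ is at most $C\Delta^\beta\dd A\le C\,\dd A$ in modulus. Take expectations at $\theta$, use Lemma \ref{legall}, and let $z\downarrow0$. The result is
\begin{equation}\label{energy}
\EE\,\mathcal I(\theta)\le C,\qquad\text{where}\quad\mathcal I(t)=\int_0^{t\wedge\theta}\Delta^{\beta-2}(|a|^2+\mu)\,\dd s .
\end{equation}

\medskip
\noindent{\bf Step D: the contribution of one collision.} Let $0<\ell\le1$. Let $T$ be a stopping time, and work on the event that $T<\theta$, $V(T)=0$ and $\ell\le\Delta(T)\le2\ell$. We claim that, with conditional probability at least $c$,
\begin{equation}\label{trial}
\theta\le T+\ell^2\qquad\text{or}\qquad\mathcal I(T+\ell^2)-\mathcal I(T)\ge c\,\ell^\beta .
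\end{equation}

Since $|V'(T)|=\Delta(T)\ge\ell$, one gap of $X'(T)$ is at least $\ell/\sqrt2$. So some particle $k$ keeps its rank in $X'$ as long as $|V'-V'(T)|\le\ell/4$. As $\alpha>0$, the $\sigma_j$ are not all equal. Choose a rank $j$ with $\sigma_j\ne\sigma_{r'_k(T)}$.

Let $0<u\le1$. Rescale by $\sqrt u\,\ell$ and apply Proposition \ref{support} to $V$, which starts from $0$. With probability at least $c_0$, particle $k$ has rank $j$ in $X$ at all times of $[T+u\ell^2/2,\,T+u\ell^2]$ that precede $\theta$. Here $c_0$ depends on neither $u$ nor $\ell$. The probability that $V$ or $V'$ moves by $\ell/4$ between $T$ and $(T+u\ell^2)\wedge\theta$ is at most $Cu$. Fix $u$ with $Cu\le c_0/2$. Then with probability at least $c_0/2$, either $\theta\le T+\ell^2$, or $|a|\ge c$ and $\Delta\le3\ell$ during a time $u\ell^2/2$. This proves \eqref{trial}.

If instead $V(T)=0$ and $\Delta(T)=0$, the bound on the displacements alone gives \eqref{trial}, with $c\mu\ell^\beta$ in place of $c\ell^\beta$.

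\medskip
\noindent{\bf Step E: summing over scales.} Let $E_\ell$ be the set of times $t<\theta$ at which $V=0$ and $\ell\le\Delta\le2\ell$. Let $T_1$ be its first point, and $T_{k+1}$ its first point in $[T_k+\ell^2,\infty)$. Let $\nu$ be the number of times so obtained. The intervals $[T_k,T_k+\ell^2)$ are disjoint and cover $E_\ell$. The first alternative in \eqref{trial} holds for at most one $k$. So \eqref{trial} and \eqref{energy} give $\EE\nu\le C\ell^{-\beta}$, and then \eqref{Lbound} gives
\begin{equation}\label{scale}
\EE\int_0^\theta\one_{\{\ell\le\Delta\le2\ell\}}\,\dd L\le C\ell^\alpha\,\EE\nu\le C\ell^{\alpha-\beta}.
\end{equation}
The same argument, applied to the times at which $V=0$ and $\Delta=0$, bounds $\EE\int_0^\theta\one_{\{\Delta=0\}}\dd L$ by $C\mu^{-1}\ell^{\alpha-\beta}$ for every $\ell\le1$. This expectation is therefore zero.

Summing \eqref{scale} over dyadic scales, we obtain
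\[
\EE\int_0^\theta\one_{\{\Delta\le\ell\}}\,\dd L\le C\ell^{\alpha-\beta},\qquad0<\ell\le1,
\]
uniformly in small $\mu$. The process $L$ is continuous and does not depend on $\mu$. By \eqref{lusin}, the integral tends to $L(S)$ in probability as $\mu\downarrow0$. Fatou's lemma gives $\EE L(S)\le C\ell^{\alpha-\beta}$. Letting $\ell\downarrow0$, we conclude that $L(S)=0$.
\end{proof}

\subsection{Systems with finitely or infinitely many particles}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $X$ be a strong solution on $[0,S]$. Fix a rational $s\ge0$ and a set $J$ of three indices. Consider the event that $s<S$ and that, at time $s$, the particles of $J$ occupy the ranks $j-1,j,j+1$ and touch no other particle. On this event, follow them from time $s$ until one of them meets another particle, or until $S\wedge(s+1)$ if that comes first. Off this event, stop them immediately.

This gives a solution of the three-particle system driven by $(W_i(s+\cdot)-W_i(s))_{i\in J}$. It satisfies the hypotheses of Proposition \ref{nopass} with
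\[
\Theta=\big(W|_{[0,s]},\ (W_i)_{i\notin J}\big).
\]
So almost surely it has no total collision before its terminal time. Every point of $\mathcal Z_j\cap[0,S)$ would be such a collision for some $s$ and $J$. There are countably many choices, and therefore $\mathcal Z_j\cap[0,S)=\emptyset$ almost surely.

By Proposition \ref{occur}, no solution on a deterministic interval $[0,T]$ has this property. Hence no such solution is strong. Since a weak solution exists, the argument of Yamada and Watanabe shows that pathwise uniqueness fails on $[0,T]$ as well.
\end{proof}

\end{document}
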